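# Counting surfaces on local Calabi–Yau 4-folds: PT₁–Seiberg–Witten correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be any smooth projective surface and $X=\mathrm{Tot}(L_1\oplus L_2)$ with $L_1\otimes L_2\cong K_S$. We determine the equivariant $\mathrm{PT}_1$ surface counting invariants of $X$ in all degrees and with all descendents. The answer is a sum over partitions in which each box contributes one operator, built from the Seiberg–Witten invariants and the Hilbert schemes of points of $S$. When $p_g(S)>0$, we evaluate the generating series of Nekrasov genera in closed form and find an algebraic function.

## 1. Introduction

### 1.1. Overview

Let $S$ be a smooth connected projective surface with canonical bundle $K$. For line bundles with $L_1\otimes L_2\cong K$, the total space
$$p:X=\mathrm{Tot}(L_1\oplus L_2)\to S$$
is a Calabi–Yau 4-fold. The torus $T=\mathbb C^*$ acts on the fibres with weights $(t,t^{-1})$ and preserves the volume form. We write $\mathsf L_1=L_1t$ and $\mathsf L_2=L_2t^{-1}$.

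A *$\mathrm{PT}_1$ pair* on $X$ is a pure 2-dimensional sheaf $F$ with proper support, together with a section whose cokernel has dimension at most 1 [BKP1]. Let $P=P_{d,\beta,n}$ be the moduli space of such pairs for which $E=p_*F$ has rank $d$, first Chern class $\beta$ and Euler characteristic $n$. It carries the virtual structures of Oh–Thomas [OT]. We always use the global orientation of Proposition 2.1.

For a line bundle $L$ on $S$, Bae–Kool–Park [BKP2] define the *Nekrasov genus* by $T$-localization. We collect these numbers in the series
$$Z_d=\sum_{\beta,n}\chi\big(P_{d,\beta,n},\ \widehat{\mathcal O}^{\rm vir}\otimes[\,y\,R\Gamma(F\otimes L)^\vee]\big)\,q^n\mathsf Q^\beta .$$
Here $[w]=w^{1/2}-w^{-1/2}$, extended multiplicatively to $K$-theory classes.

These geometries model multiple covers of a surface, as local curves do for curve counting [OkP].

**Question.** Can the surface counting theory of $X$ be solved for all $d$? What information about $S$ does it contain?

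In [BKP2], finitely many coefficients of $Z_d$ are computed for $\mathcal O_{\mathbb P^2}(-1)\oplus\mathcal O_{\mathbb P^2}(-2)$ and $d\le4$. That computation assumes a conjecture on toric fixed loci and chooses a sign at each fixed point. We answer the question for all $S,L_1,L_2,d$, without these assumptions.

### 1.2. The PT₁–Seiberg–Witten correspondence

A $T$-fixed pair decomposes as $E=\bigoplus_{c\in\mathbb Z}E_c\,\mathsf L_1^{-c}$. There is a partition $\lambda$ of $d$ such that $\operatorname{rk}E_c$ is the number of boxes $\square=(i,j)\in\lambda$ with content $c(\square)=i-j$ equal to $c$. Let $M_v\subset P^T$ be the locus where $(E_c)_c$ has numerical class $v$. Localization reduces all descendent and $K$-theoretic invariants to integrals of descendents over $[M_v]^{\rm vir}$.

The building block has rank one. A *test family* is a sheaf
$$N=\mathcal I\otimes\mathcal P\otimes\mathcal O(1)\quad\text{on } S\times B,\qquad B=S^{[n]}\times\mathrm{Pic}_{c_1}(S)\times\mathbb P^M,$$
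where $\mathcal I$ is the universal ideal sheaf and $\mathcal P$ is a normalized Poincaré bundle. For a numerical class $\alpha$ of rank zero, let $\rho:B_\alpha\to B$ parametrize inclusions $N_b\subset F$ with $F$ torsion-free and $F/N_b$ of class $\alpha$.

Put $\delta=c_1(\alpha)$. Apart from the last two factors of $B$, the space $B_\alpha$ is a nested Hilbert scheme $S^{[n,n']}_\delta$ of [GSY]. By Gholampour–Thomas [GT], its virtual class pushes forward to
$$c_{n+n'}\big(R\pi_*\mathcal O(\mathcal D)-R\mathcal Hom_\pi(\mathcal I,\mathcal I'(\mathcal D))\big)\cap[S^{[n]}\times S^{[n']}]\times[S_\delta]^{\rm vir}.\tag{1.1}$$
Here $S_\delta$ is the Hilbert scheme of divisors of class $\delta$, with universal divisor $\mathcal D$. Its virtual class is the Seiberg–Witten invariant of $\delta$ [DKO, CK].

Order the boxes $\square_1,\dots,\square_d$ of $\lambda$ by any standard tableau, and put $c_k=c(\square_k)$. Given rank zero classes $Q_1,\dots,Q_d$, start from $E^{(0)}=0$. For $c=c_k$ define
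$$N_k=\delta_{c,0}\mathcal O+E^{(k-1)}_{c-1}+K^{-1}E^{(k-1)}_{c+1}-(1+K^{-1})E^{(k-1)}_c,\qquad F_k=N_k+Q_k .$$
We obtain $E^{(k)}$ by adding $F_k$ to $E^{(k-1)}_c$. Each $N_k$ has rank one. Put
$$\varepsilon=\sum_k\chi\big(F_k,\ E^{(k-1)}_{c_k+1}-E^{(k-1)}_{c_k}\big).$$

**Theorem 1.1.** *Let $S$ be any smooth connected projective surface.*

*(1) Fix $\alpha$ and $c_1$, and let $g$ be a polynomial in the descendents of a class $Q$. There is a unique polynomial $\mathsf G_\alpha(g)$ in $c_2(N)$ and the descendents of a rank one class $N$ such that, for every test family,*
$$\mathsf G_\alpha(g)(N)=\rho_*\big(g(F-N)\cap[B_\alpha]^{\rm vir}\big).$$

*(2) For every polynomial $f$ in the descendents of the $E_c$,*
$$\int_{[M_v]^{\rm vir}}f(E)=\sum_{\alpha_d}\cdots\sum_{\alpha_1}(-1)^\varepsilon\ \mathsf G_{\alpha_1}\circ\cdots\circ\mathsf G_{\alpha_d}\big(f(E^{(d)})\big).\tag{1.2}$$
*Here $Q_k$ has class $\alpha_k$, and the classes are constrained so that $E^{(d)}$ has class $v$. The operator $\mathsf G_{\alpha_k}$ acts on the variable $Q_k$ and is evaluated at $N_k$. Taken from the inside out, each sum has finitely many non-zero terms.*

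The polynomial extension in (1) is essential, because $c_2(N_k)$ can be negative (Example 4.4).

If $H^1(\mathcal O_S)=0$, then $[S_\delta]^{\rm vir}$ is an integer $\mathrm{SW}(\delta)$ times a linear subspace of $|\delta|$.

**Corollary 1.2.** *If $H^1(\mathcal O_S)=0$, then all $Z_d$, and all equivariant descendent invariants, depend only on the lattice $H^2(S,\mathbb Z)$, the classes $K,L_1,L$ and the function $\mathrm{SW}$.*

### 1.3. Surfaces with a holomorphic 2-form

Suppose $p_g(S)>0$. Only finitely many classes $\delta$ then contribute. They satisfy $\delta^2=\delta K$, and $\mathrm{SW}(\delta)=\deg[S_\delta]^{\rm vir}$.

The *hook* of $\square=(i,j)$ consists of the boxes $(i',j)$ with $i'\ge i$ and $(i,j')$ with $j'>j$. Let $h(\square)$ be its size, and let $\ell(\square)$ be the number of boxes of the second kind. Write $\square\prec\square'$ if $\square'\neq\square$ lies in the hook of $\square$.

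The *rim hook* of $\square$ consists of the boxes $(i',j')\in\lambda$ with $i'\ge i$, $j'\geq j$ and $(i'+1,j'+1)\notin\lambda$. Let $\mathcal O_\lambda$ and $R_\square$ be the sums of $\mathsf L_1^{-i'}\mathsf L_2^{-j'}$ over $\lambda$ and over this rim hook. Define
$$\mathcal Y_\lambda(u)=q\,[y/u]\,\frac{\prod_{\square\ \rm removable}[u\,t^{c(\square)}]}{\prod_{\square\ \rm addable}[u\,t^{c(\square)}]},\qquad Y_\square(x)=\prod_{\square'\succeq\square}\mathcal Y_\lambda\big(x\,t^{-c(\square')}\big).$$
The rational function $Y_\square$ has a simple zero at $x=1$. So the *Bethe equation* $Y_\square(x)=1$ has a unique solution $x_\square=1+O(q^{-h(\square)})$.

For divisor classes $\boldsymbol\delta=(\delta_\square)_{\square\in\lambda}$, put
$$E_{\boldsymbol\delta}=\mathcal O_\lambda+\sum_\square x_\square R_\square\,(\mathcal O(\delta_\square)-\mathcal O),\qquad\sigma_\lambda=\sum_{(i,j)\in\lambda,\ i<j}\chi(K^{i+1}).$$
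Writing $\langle A,A'\rangle$ for the class of $R\mathrm{Hom}_S(A,A')$, set
$$\mathsf H(E)=\langle\mathcal O,E\rangle-\langle E,E\rangle+\langle E,E\mathsf L_1\rangle,\qquad\mathsf T(E)=\mathsf H(E)-y\,\langle\mathcal O,EL\rangle^\vee .$$
We treat the $x_\square$ as characters. By Riemann–Roch, $\mathsf T(E_{\boldsymbol\delta})$ is an explicit Laurent polynomial in $t,y$ and the $x_\square$.

**Theorem 1.3.** *If $p_g(S)>0$, then*
$$Z_d=\sum_{|\lambda|=d}(-1)^{\sigma_\lambda}\sum_{\boldsymbol\delta}q^{\chi(E_{\boldsymbol\delta})}\mathsf Q^{c_1(E_{\boldsymbol\delta})}\Big[\sum_\square\delta_\square^2-\mathsf T(E_{\boldsymbol\delta})\Big]\prod_{\square\in\lambda}\mathrm{SW}(\delta_\square)\,\Delta_\square^{\,\delta_\square^2},$$
*where*
$$\Delta_\square=(-1)^{\ell(\square)+1}\,x_\square Y_\square'(x_\square)\prod_{\square'\succ\square}\big(1-Y_{\square'}(x_\square)\big).$$
*The bracket is simplified as a rational function before the roots are substituted. In particular, $Z_d$ involves only finitely many classes $\beta$, and each coefficient is an algebraic function of $q$.*

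**Example 1.4.** Let $S$ be minimal of general type with $p_g>0$, and put $\chi=\chi(\mathcal O_S)$. The only non-zero invariants are $\mathrm{SW}(0)=1$ and $\mathrm{SW}(K)=(-1)^\chi$ [CK]. Each partition therefore contributes $2^d$ terms. For $d=1$,
$$Z_1=q^\chi\frac{[y]^{\chi(L)}}{[t]^{\chi(L_1)}}\left(1+(-1)^\chi\,\mathsf Q^K\,\frac{[y/x]^{KL}\big([t][x]\,xY'(x)\big)^{K^2}}{[tx]^{KL_1}[t/x]^{KL_2}}\right),\qquad Y(x)=q\frac{[y/x][x]}{[tx][x/t]}=1 .$$

### 1.4. Relations to earlier work

When $\lambda$ is a hook, $M_v$ is built from nested Hilbert schemes, which can be treated as in [GT]. Such spaces also give the vertical part of Vafa–Witten theory; see [AKL]. For other $\lambda$, some $E_c$ has higher rank, and that description is unavailable.

Our proof has two new steps.

1. A reflection functor removes one box from $\lambda$, at the cost of a wall-crossing by sheaves of dimension at most 1. Surface counting thus reduces to curve counting on $S$.
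2. We show that this wall-crossing is a universal operator, and identify it on test families.

Reflection functors are due to Nakajima, Lusztig and Maffei [Nak2, Maf]. Their use here was suggested by the way Nagao–Nakajima [NN] reach a trivial chamber for curves on the conifold.

The wall-crossing argument is Mochizuki's [Moc], as adapted in [NY, Joy]. Wall-crossing theorems for 4-folds are proved by Bojko [Boj], who uses the cotangent structure of local 4-folds, and by Bojko–Kuhn–Liu–Thimm [BKLT]. We prove the weak form that we need.

The reduction to a canonical curve follows Oprea–Pandharipande [OP]. Bethe roots appear for stable pairs on local curves in the work of Schimpf [Sch].

### 1.5. Open questions

Our results concern $\mathrm{PT}_1$ pairs and split normal bundles. They do not address the DT–PT₀ conjecture of [BKP2], or compact 4-folds. For $p_g=0$ we obtain (1.2), but no closed form for $Z_d$.

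Doan–Walpuski [DW] propose weighting Cayley submanifolds by counts of ADHM monopoles. The space $P$ is an algebraic analogue of their moduli space (Proposition 2.1). It would be interesting to know whether Theorem 1.3 has a version for smooth 4-manifolds.

### 1.6. Notation and conventions

- We work over $\mathbb C$, with rational cohomology. Tensor products and pullbacks are often suppressed.
- For families on $S\times M$, we write $\pi$ for the projection to $M$ and $\langle A,A'\rangle=R\mathcal Hom_\pi(A,A')$. Its rank is $\chi(A,A')$. Serre duality reads $\langle A,A'\rangle^\vee=\langle A',AK\rangle$.
- The *numerical class* of $A$ is $(\operatorname{rk},c_1,\chi)$, with $c_1\in H^2(S,\mathbb Z)$ algebraic.
- The *descendents* of $A$ are the classes $\pi_*(\mathrm{ch}_k(A)\gamma)$ of positive degree, with $\gamma$ in a basis of $H^*(S)$. Polynomials in them are supercommutative. Degree means half the cohomological degree.
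- We fix an ample line bundle $\mathcal O_S(1)$, which defines $\deg$. We write $\mathcal O_p$ for the class of a point.

## 2. Preliminaries

### 2.1. Shifted cotangent bundles

Let $\mathfrak N$ be a derived Artin stack. Then $T^*[-2]\mathfrak N$ is $(-2)$-shifted symplectic [Cal]. Its tangent complex is an extension of $T_{\mathfrak N}$ by $T_{\mathfrak N}^\vee[-2]$, which defines the *cotangent orientation*.

We only use open substacks whose truncations are separated algebraic spaces with the resolution property. These carry Oh–Thomas classes [OT], [Par1, App. A], with the following properties.

**(C1)** If $\mathfrak N$ is a quasi-smooth algebraic space, the class is the Behrend–Fantechi class of $\mathfrak N$ [OT, §8].

**(C2)** The class is compatible with pullback along smooth maps $\mathfrak N'\to\mathfrak N$, and with products by quasi-smooth schemes. This is the virtual pullback formula [Par1], [Par2, Thm. C].

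**(C3)** For a $\mathbb C^*$-action induced from $\mathfrak N$, virtual localization holds. The fixed loci have their cotangent orientations, and $\sqrt e(N^{\rm vir})=e(T_{\mathfrak N}^{\rm mov})$ [OT, §7], [Par1, App. A].

**(C4)** Let $V$ be a perfect complex on a stack $\mathfrak B$. Then
$$T^*[-2]\mathrm{Tot}(V)\cong T^*[-2]\mathrm{Tot}(V^\vee[-2]).$$
Indeed, both are the symplectic pushforward of $\mathrm{Tot}(V\oplus V^\vee[-2])$ along $\mathfrak B\to\mathrm{pt}$ [Par2, Thm. A]. The two orientations exchange an isotropic summand with its dual, so they differ by $(-1)^{\operatorname{rk}V}$.

### 2.2. Moduli spaces and virtual localization

Let $\mathfrak N$ parametrize a coherent sheaf $E$ on $S$ with maps $\phi_1:E\to EL_1$ and $I:\mathcal O\to E$. Its tangent complex has class $\mathsf H(E)$. By Serre duality, $T^*[-2]\mathfrak N$ parametrizes in addition maps $\phi_2:E\to EL_2$ and $J:E\to K$ with
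$$[\phi_1,\phi_2]+IJ=0.$$

**Proposition 2.1.** *The space $P$ is the open locus where $E$ is torsion-free and generically generated from $I$ by $\phi_1,\phi_2$. It has a global orientation for which the invariants of [BKP2] equal those of the cotangent structure.*

*Proof.* On this locus $J$ vanishes generically [Nak1, Ch. 2], hence everywhere. The spectral correspondence therefore gives a bijection on points.

Let $\overline X=\mathbb P(\mathcal O\oplus L_1\oplus L_2)$, with divisor $D$ at infinity. The ADHM monad
$$EK^{-1}(-D)\to E\otimes(L_1^{-1}\oplus L_2^{-1})\oplus\mathcal O\to E(D)$$
defines a morphism to the derived stack of perfect complexes on $\overline X$ with trivial determinant. It sends our points to $I^\bullet=[\mathcal O\to F]$.

Its differential is the usual identification of the ADHM deformation complex with $R\mathrm{Hom}(I^\bullet,I^\bullet(-D))[1]$, applied along the fibres $\mathbb P^2$. We have $R\Gamma(\mathcal O(-D))=0$, and the trace-free part is supported away from $D$. So this complex is $R\mathrm{Hom}(I^\bullet,I^\bullet)_0[1]$. The morphism is therefore étale. It identifies the moduli spaces and their obstruction theories.

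Let $\omega_0$ be the Serre duality form and $\omega_1$ the cotangent form. The intrinsic normal cone is isotropic for both, hence for $\omega_s=(1-s)\omega_0+s\omega_1$. Both forms have the same weight under dilation of the fibres of $X$. Thus the locus in $P\times\mathbb A^1$ where $\omega_s$ degenerates is closed and invariant under dilation.

Every dilation orbit has a limit in the projective locus of pairs supported set-theoretically on $S$. So the set of $s$ for which $\omega_s$ degenerates somewhere is closed. It does not contain $0$ or $1$, so it is finite. Transport the cotangent orientation along a path from $1$ to $0$ avoiding this set, and apply deformation invariance. ∎

The generic fibre of a $T$-fixed pair is a $T$-fixed point of $\mathrm{Hilb}^d(\mathbb C^2)$, that is, a partition. This gives the decomposition $P^T=\bigsqcup_v M_v$. Let $\mathsf H^f$ be the fixed part of $\mathsf H$, and put $\mathsf T^m=\mathsf T-\mathsf H^f$. By localization and Riemann–Roch [OT, §§6–7], the contribution of $M_v$ to the Nekrasov genus is
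$$\int_{[M_v]^{\rm vir}}\widehat A(\mathsf H^f)\,\mathrm{ch}[-\mathsf T^m],\qquad\mathsf H^f=\langle\mathcal O,E_0\rangle+\sum_c\langle E_c,E_{c+1}-E_c\rangle,\tag{2.1}$$
where $\widehat A$ is the multiplicative class of $z/[e^z]$.

### 2.3. Descendents of test families

**Lemma 2.2.** *Fix $c_1$. A polynomial in $c_2(N)$ and the descendents of $N$ which vanishes on all test families is zero.*

*Proof.* A triangular change of variables replaces the descendents of $N$ by those of $\mathrm{ch}_1(N)$ and of $\mathrm{ch}_{\ge2}(N\otimes\det N^{-1})$. As $M\to\infty$, the former freely generate $H^*(\mathrm{Pic}_{c_1}\times\mathbb P^M)$.

The latter generate $H^*(S^{[n]})$ [LQW]. By Göttsche's formula, the Poincaré series of $S^{[n]}$ converges to that of the free algebra on these generators. So there are no relations in a given degree once $n\gg0$. Finally, a polynomial in $n$ which vanishes for all large $n$ is zero. ∎

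### 2.4. Rim hooks

For $\square=\square_k=(i,j)$, put $\widetilde Q_\square=K^jQ_k$ and $\widetilde N_\square=K^jN_k$.

**Lemma 2.3.** *We have*
$$\sum_cE^{(d)}_c\mathsf L_1^{-c}=\mathcal O_\lambda+\sum_\square R_\square\widetilde Q_\square,\qquad\widetilde N_\square\equiv\mathcal O+\sum_{\square'\prec\square}\widetilde Q_{\square'},$$
*where the congruence is modulo multiples of the classes $(1-K^{-1})Q_l$.*

*Proof.* Put $\psi_{c+1/2}=E_c-K^{-1}E_{c+1}+1_{c<0}$. Initially row $j$ labels the position $-j-\frac12$, where $\psi=1$. Column $i$ labels the position $i+\frac12$, where $\psi=0$.

Adding the box $(i,j)$ exchanges these two labels. If their values are $u$ for the row and $w$ for the column, then $N_k=u-w$. The new values are
$$u+Q_k\quad\text{and}\quad(1-K^{-1})u+K^{-1}w-K^{-1}Q_k .$$
This gives the second formula. It also gives $E=\mathcal O_\lambda$ when all $Q_k$ vanish.

Let $\lambda'_i$ be the height of column $i$. The coefficient of $\widetilde Q_{(i,j)}$ in the final values is:

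- $K^{-j}$ for row $j$;
- $-K^{-\lambda'_i}$ for column $i$;
- $(1-K^{-1})K^{1-\lambda'_{i'}}$ for each column $i'>i$ meeting row $j$;
- zero otherwise.

These are exactly the differences $E_c-K^{-1}E_{c+1}$ for $R_{(i,j)}$. ∎

## 3. Quiver sheaves

### 3.1. Reflection

Let $(B,\mathcal W)$ be either $(\mathrm{pt},\mathcal O_S)$ or a test family. A *quiver sheaf* consists of a point $b\in B$, finitely many non-zero coherent sheaves $E_c$, and maps
$$\phi_1:E_c\to E_{c+1},\quad\phi_2:E_{c+1}\to E_cK,\quad I:\mathcal W_b\to E_0,\quad J:E_0\to\mathcal W_bK,$$
satisfying $[\phi_1,\phi_2]+IJ=0$. Put
$$W_c=E_{c-1}\oplus E_{c+1}K^{-1}\oplus\delta_{c,0}\mathcal W_b .$$
The arrows at $c$ combine to maps $\mathrm{in}_c:W_c\to E_c$ and $\mathrm{out}_c:E_c\to W_cK$, and the equation reads $\mathrm{in}_c\circ\mathrm{out}_c=0$.

Quiver sheaves form the $(-2)$-shifted cotangent bundle of the stack of $(b,E,\phi_1,I)$. This gives the *standard* orientation. By (C4) we may reverse arrows so that a given node $c$ becomes a sink or a source. The resulting *sink* and *source* orientations differ from the standard one by
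$$(-1)^{\chi(E_c,E_{c+1})}\quad\text{and}\quad(-1)^{\chi(E_{c-1}+\delta_{c,0}\mathcal W,\ E_c)}\tag{3.1}$$
respectively.

A subobject is *unframed* if $J$ vanishes on it. A quotient is *unframed* if the image of $I$ vanishes in it. Let $\theta=(\theta_c)$ be real numbers, linearly independent over $\mathbb Q$. A quiver sheaf is *generically stable* if, over the function field of $S$:

- $\theta(\operatorname{rk})<0$ on all non-zero unframed subobjects;
- $\theta(\operatorname{rk})>0$ on all non-zero unframed quotients.

Let $M_v(\theta)$ parametrize generically stable quiver sheaves with all $E_l$ torsion-free. If $B=\mathrm{pt}$ and all $\theta_l<0$, this is $M_v$.

Fix $c$ with $\theta_c<0$. Let $M^\circ_v(\theta)$ parametrize generically stable quiver sheaves for which $\mathrm{in}_c$ is surjective and $E_l$ is torsion-free for $l\ne c$. Define $s_c\theta$ by $\theta_c\mapsto-\theta_c$ and $\theta_{c\pm1}\mapsto\theta_{c\pm1}+\theta_c$.

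**Lemma 3.1.** *Replacing $E_c$ by $E'_c=\ker(\mathrm{in}_c)\otimes K$ gives an isomorphism $M^\circ_v(\theta)\cong M_{v'}(s_c\theta)$. It identifies the virtual class for the sink orientation with that for the source orientation.*

*Proof.* Kernels and cokernels identify the derived stack of surjections $W_c\to E_c$ with that of injections $E'_cK^{-1}\to W_c$. They therefore identify the shifted cotangent bundles, with their orientations.

On points, the new outgoing map is the inclusion, and the new incoming map is $\mathrm{out}_c\circ\mathrm{in}_c$. At a general point of $S$ this is the reflection functor, which exchanges $\theta$-stability and $s_c\theta$-stability [Nak2, Maf].

The sheaf $E'_c$ is torsion-free because $W_c$ is. Conversely, $s_c\theta$-stability makes the outgoing map generically injective. It is then injective if $E'_c$ is torsion-free. ∎

### 3.2. Intermediate moduli spaces

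For a torsion sheaf $Q$, put $p_\mu(Q)=\chi(Q)-\mu\deg Q$ for $\mu\in\mathbb R$, and $p_\infty(Q)=-\deg Q$. Let $\mathfrak M^\mu_v$ be the stack of generically stable quiver sheaves of class $v$ such that:

- $E_l$ is torsion-free for $l\neq c$;
- $p_\mu\le0$ on all torsion subsheaves of $E_c$;
- $p_\mu\ge0$ on all quotients of the torsion sheaf $\operatorname{coker}(\mathrm{in}_c)$.

These conditions are open, by the usual Quot scheme argument [HL, §2.3].

Let $\mathfrak M^{\mu-}_v$ be the open locus with no non-zero such subsheaf having $p_\mu=0$. Define $\mathfrak M^{\mu+}_v$ in the same way using quotients. Thus $\mathfrak M_v^{\infty+}=M_v^\circ(\theta)$. We regard 0-dimensional sheaves as semistable of slope $\infty$.

**Lemma 3.2.** *The union over $\mu$ of the $\mathfrak M^\mu_v$ is bounded, and there are finitely many walls. We have $\mathfrak M_v^\mu=M_v(\theta)$ for $\mu\ll0$ and $\mathfrak M_v^\mu=\mathfrak M_v^{\infty-}$ for $\mu\gg0$.*

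*Proof.* Let $\overline E$ be the quotient of $E$ by its torsion $E_{\rm tor}\subset E_c$. Let $\overline E^{\ge s}$ be the Harder–Narasimhan truncation at each node, and let $s_0$ be the slope of $\mathcal W_b$.

The arrows change slopes by at most $|\deg K|$. So for $s$ outside a set of bounded measure, $\overline E^{\ge s}$ is an unframed subobject if $s>s_0$, and $\overline E/\overline E^{\ge s}$ is an unframed quotient if $s<s_0$. Now
$$\sum_l\theta_l(\deg\overline E_l-s_0\operatorname{rk}\overline E_l)=\int_{s_0}^\infty\theta(\operatorname{rk}\overline E^{\ge s})\,ds-\int_{-\infty}^{s_0}\theta(\operatorname{rk}\overline E/\overline E^{\ge s})\,ds .\tag{3.2}$$
The left side is a constant plus $|\theta_c|\deg E_{\rm tor}$. By generic stability, the right side is at most $C-\epsilon\max|s-s_0|$, where $s$ runs over the Harder–Narasimhan slopes and $\epsilon>0$.

Hence these slopes and $\deg E_{\rm tor}$ are bounded, independently of $\mu$. By Maruyama's boundedness theorem, the $E_l$ with $l\ne c$ form bounded families, and $\chi(\overline E_c)$ is bounded above. Equivalently, $\chi(E_{\rm tor})$ is bounded below.

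For finite $\mu$ we have $\chi(E_{\rm tor})\le\mu\deg E_{\rm tor}$. So $E_{\rm tor}=0$ for $\mu\ll0$. If $\mu$ is bounded above, then $\chi(E_{\rm tor})$ is bounded, and so is the maximal slope of $E_{\rm tor}$. Hence $E_c$ is bounded.

The kernel of $\mathrm{in}_c$ is a subsheaf of the bounded torsion-free sheaf $W_c$. Its rank is fixed and its degree is bounded below. So its degree and Euler characteristic are bounded above, and the same holds for $\operatorname{coker}(\mathrm{in}_c)$. For $\mu\gg0$ the cokernel is therefore 0-dimensional of bounded length, and $E_c$ is again bounded.

Finally, walls lie in a bounded interval and have bounded denominators. ∎

Let $v-\alpha$ denote the class obtained by subtracting $\alpha$ at the node $c$. The same estimates give:

$(*)$ If $\deg\alpha\ge0$ and $M^\circ_{v-\alpha}(\theta)\neq\varnothing$, then $\deg\alpha$ and $\chi(\alpha)$ are bounded above in terms of $v$.

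**Proposition 3.3.** *Fix the ranks, and suppose that all $M^\circ_v(\theta)$ are proper. Then every $\mathfrak M_v^\mu$ has a proper good moduli space. The spaces $\mathfrak M_v^{\mu\pm}$, and in particular $M_v(\theta)$, are proper.*

*Proof.* The defining conditions say that the lexicographically ordered additive function
$$\mathbf p(E)=\Big(\theta(\operatorname{rk}E),\ \sum_{l\neq c}\deg E_l,\ \sum_{l\ne c}\chi(E_l),\ p_\mu(E_c)\Big)$$
is $\le0$ on unframed subobjects and $\ge0$ on unframed quotients. Assign a value to the framing so that $\mathbf p(v)=0$.

The stack of all quiver sheaves is affine over $B\times\prod\mathrm{Coh}(S)$. It is therefore $\Theta$-reductive and S-complete [AHH, §7]. We check that the limits required by these two conditions are semistable.

For $\Theta$-reductivity, the limit is the graded object of a semistable object, for a filtration whose steps have $\mathbf p=0$. It is therefore semistable.

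For S-completeness, the limit is the common graded object of opposite filtrations on two semistable objects. Its parts of weight $\ge k$ and of weight $<k$ both have $\mathbf p\le0$. Their values sum to zero, so both vanish, and the limit is semistable.

By [AHH, Thm. A], $\mathfrak M_v^\mu$ has a separated good moduli space $\overline M$.

A closed point is the sum of a stable framed object and a semistable sheaf of slope $\mu$ at the node $c$. So $\overline M$ is covered by finitely many images of products of some $\mathfrak M^{\mu+}_{v-\alpha}$ with a projective moduli space of sheaves. It is proper if these spaces $\mathfrak M^{\mu+}_{v-\alpha}$ are proper.

The loci $\mathfrak M_v^{\mu\pm}$ are the GIT stable loci for the two signs of $\det H^0(E_c(m))$, with $m\gg0$. They are projective over $\overline M$. We conclude by induction on $\deg v_c$, which is bounded below by (3.2), and by descending induction on the walls, starting at $\mu=\infty$. ∎

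## 4. The PT₁–Seiberg–Witten correspondence

In §§4.1–4.2 we assume the hypothesis of Proposition 3.3 and use the sink orientation at $c$.

### 4.1. Crossing one wall

Fix $\mu$, and take $m$ such that $H^{>0}(E_c(m))=0$ on $\mathfrak M^\mu_v$. Put
$$V=H^0(E_c(m))\oplus\mathbb C^r,\qquad \mathsf n=\operatorname{rk}V .$$
The trivial summand belongs to the framing. It allows $\mathsf n$ to be any sufficiently large integer.

For a class $\alpha$ of slope $\mu$, let $\mathsf n_\alpha=\chi(\alpha(m))$. Let $P_\alpha$ be the projective moduli space of maps $\mathcal O(-m)\to Q$, where $Q$ is semistable of class $\alpha$ and the image lies in no proper subsheaf of slope $\mu$. It is quasi-smooth, with virtual tangent class $H^0(Q(m))-\langle Q,Q\rangle$. The cycle
$$\Pi_\alpha=e\big(H^0(Q(m))/\mathcal O\big)\cap[P_\alpha]^{\rm vir}$$
has dimension $1+c_1(\alpha)^2$. Define an operator on descendent polynomials by
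$$\mathsf P_\alpha f=\operatorname{Res}_z\int_{\Pi_\alpha}\frac{f(E_c+Qe^z)}{e(\nu)},\qquad\nu=\langle W_c-E_c,Qe^z\rangle-\langle Qe^z,E_c\rangle .$$
The residue is the coefficient of $z^{-1}$ in the expansion at $z=\infty$.

**Proposition 4.1.** *There are rational numbers $C(\mathsf n;\mathsf n_1,\dots,\mathsf n_s)$, depending only on the displayed integers and equal to 1 for $s=0$, such that*
$$\int_{[\mathfrak M_v^{\mu-}]^{\rm vir}}f=\sum_{s\ge0}\ \sum_{\alpha_1,\dots,\alpha_s}C(\mathsf n;\mathsf n_{\alpha_1},\dots,\mathsf n_{\alpha_s})\int_{[\mathfrak M^{\mu+}_{v-\sum\alpha_i}]^{\rm vir}}\mathsf P_{\alpha_s}\cdots\mathsf P_{\alpha_1}f .$$
*The $\alpha_i$ run over non-zero classes of slope $\mu$.*

*Proof.* Let $\mathfrak F\to\mathfrak M_v^\mu$ be the bundle of full flags $V_1\subset\dots\subset V_{\mathsf n}=V$. Choose generic weights $A_1\gg\dots\gg A_{\mathsf n}>0$. For $a>0$, consider GIT relative to the good moduli space, with linearization $\bigotimes_i(V_i/V_{i-1})^{a-A_i}$.

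An unframed subobject or quotient $Q$ of slope $\mu$ inherits a flag on $H^0(Q(m))$. Let $\mathcal J(Q)\subset\{1,\dots,\mathsf n\}$ be its set of jumps. By the Hilbert–Mumford criterion, semistability means that the average of the $A_i$ over $\mathcal J(Q)$ is $\le a$ for subobjects and $\ge a$ for quotients.

For $A_{l+1}\ll a\ll A_l$, this says that $V_l$ meets every such subobject trivially and maps non-trivially to every non-zero such quotient. Call the resulting proper space $\mathfrak F_v^l$. With $T_{\rm fl}$ the tangent bundle along the flags, put
$$a_l(v;f)=\int_{[\mathfrak F_v^l]^{\rm vir}}e(T_{\rm fl})\,f .$$
For $l=0$ and $l=\mathsf n$ we obtain the full flag bundles over $\mathfrak M_v^{\mu+}$ and $\mathfrak M_v^{\mu-}$. By (C2), $a_0$ and $a_{\mathsf n}$ are $\mathsf n!$ times the corresponding integrals of $f$.

Between the chambers $l$ and $l-1$, there is one wall for each subset $\mathcal J$ with minimum $l$. A strictly polystable point on this wall is a sum $E'\oplus Q$ of two stable flagged objects, with $\mathcal J(Q)=\mathcal J$. Since the weights decrease rapidly, stability of $E'$ means $E'\in\mathfrak F^{l-1}_{v-\alpha}$. Stability of $Q$ means that the first line of its flag defines a point of $P_\alpha$. The stabilizer is $\mathbb C^*$, and it acts with weight one on $\Lambda=V_l/V_{l-1}$.

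Form $\mathbb P(\mathcal O\oplus\Lambda)$ over the semistable stack, and take the GIT quotient for the linearization midway between the two sections. All stabilizers are now trivial, so this master space is a proper algebraic space.

The flag bundle and the projective bundle are pulled back from smooth bundles over the stack $\mathfrak N$ of sheaves and undoubled arrows. So the master space is again open in a shifted cotangent bundle.

Scaling $\Lambda$ gives a $\mathbb C^*$-action. Its fixed loci are the two adjacent chambers and the products
$$\mathfrak F^{l-1}_{v-\alpha}\times\mathrm{Flag}_{P_\alpha}\big(H^0(Q(m))/\mathcal O\big),\qquad\mathsf n_\alpha=|\mathcal J| .$$
On such a product, the moving part in (C3) is $\nu+T_{\rm fl}^{\rm mov}$. The second summand cancels against the moving part of the insertion $e(T_{\rm fl})$. On the second factor, the fixed part of the insertion pushes forward to $(\mathsf n_\alpha-1)!\,\Pi_\alpha$.

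The equivariant integral over the master space is a polynomial in $z$, so its residue vanishes. Summing over $\mathcal J$ gives
$$a_l(v;f)-a_{l-1}(v;f)=\pm\sum_\alpha\binom{\mathsf n-l}{\mathsf n_\alpha-1}(\mathsf n_\alpha-1)!\ a_{l-1}(v-\alpha;\mathsf P_\alpha f),$$
with a sign independent of all the data. Iterate down to $l=0$. ∎

### 4.2. Identifying the operator

Suppose $2\operatorname{rk}E_c-\operatorname{rk}W_c=1$. Write $E_c^\circ$ for the universal sheaf at the node $c$ on $M^\circ$. Then
$$N=E_c^\circ(1+K)-W_cK$$
has rank one. For a descendent polynomial $f$, expand $f(E_c^\circ+Q)=\sum_if_i(E^\circ)\,g_i(Q)$.

**Proposition 4.2.** *The polynomials $\mathsf G_\alpha(g)$ of Theorem 1.1(1) exist, and*
$$\int_{[M_v(\theta)]^{\rm vir}}f=\sum_\alpha(-1)^{\chi(\alpha,E_c^\circ-N)}\int_{[M^\circ_{v-\alpha}(\theta)]^{\rm vir}}\sum_if_i\cdot\mathsf G_\alpha(g_i)(N).$$
*The sum is finite.*

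*Proof.* **Step 1: a universal formula.** Serre duality gives
$$e(\nu)^{-1}=(-1)^{\chi(\alpha,E_c)}\,e\big(\langle E_c(1+K^{-1})-W_c,\ Qe^z\rangle\big).\tag{4.1}$$
The class in the first slot has rank one. So $\mathsf P_\alpha$ changes degree by $\chi(\alpha)$ plus a function of first Chern classes. If $\deg\alpha$ is bounded and the slope of $\alpha$ is sufficiently negative, then $\mathsf P_\alpha f=0$.

Apply Proposition 4.1 at all walls, from $\mu\ll0$ to $\mu=\infty$. At each wall adjust $r$ so that $\mathsf n$ has one fixed value. The result is a sum over sequences $\alpha_1,\dots,\alpha_s$ of weakly increasing slope.

For a fixed sum $\alpha$, only finitely many sequences contribute. Indeed, the $c_1(\alpha_i)$ are effective or zero, the first slope is bounded below, and $\sum\chi(\alpha_i)$ is fixed.

In the factor belonging to $\alpha_i$, the class in the first slot of (4.1) is
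$$NK^{-1}+(1+K^{-1})\sum_{j>i}Q_je^{z_j}.$$
The signs multiply to $(-1)^{\chi(\alpha,E_c^\circ)}$ times a sign depending only on the sequence. We therefore obtain the asserted formula, with $\mathsf G_\alpha(g)$ replaced by some polynomial $\mathsf G^{m,\mathsf n}_\alpha(g)$ in $c_2(N)$ and the descendents of $N$.

This polynomial depends only on $S,\alpha,c_1(N),g,m,\mathsf n$. The same one serves for any finite collection of data $(B,\mathcal W,v,\theta,c)$, provided $m$, and then $\mathsf n$, are large. The sum over $\alpha$ is finite by $(*)$ and the degree bound.

**Step 2: a bound independent of the choices.** The degree of $\mathsf G_\alpha^{m,\mathsf n}(g)$ in the descendents does not depend on $m,\mathsf n$. In (4.1), the number $c_2(N)$ only occurs multiplied by $\mathrm{ch}(Q_i|_{\rm pt})$. This class has positive degree on $\Pi_{\alpha_i}$, whose dimension is independent of $m$. So all the $\mathsf G_\alpha^{m,\mathsf n}(g)$ lie in one finite-dimensional space. By Lemma 2.2, finitely many test families separate the elements of this space.

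**Step 3: test families.** Let $(B,\mathcal W)$ be a test family. Take $c=0$, $\operatorname{rk}E_0=1$ and all other $E_l=0$. Then $M^\circ$ is empty unless $E^\circ_0=\mathcal W$. In that case $M^\circ=B$ and $N=\mathcal W$.

On the other side, $M_v(\theta)=B_\alpha$ with $\alpha=v-[\mathcal W]$. Its undoubled stack is quasi-smooth, because $\mathrm{Ext}^2(F,F)\to\mathrm{Ext}^2(\mathcal W_b,F)$ is surjective. Its virtual tangent class is $T_B+\langle\mathcal W,F\rangle-\langle F,F\rangle$, as in [GSY, GT]. By (C1) and Siebert's formula [Sie], its class is $[B_\alpha]^{\rm vir}$.

Apply Step 1 to $f=g(E_0-\mathcal W)$ multiplied by an arbitrary class on $B$. It gives
$$\mathsf G_\alpha^{m,\mathsf n}(g)(\mathcal W)=\rho_*\big(g\cap[B_\alpha]^{\rm vir}\big).$$
By Step 2, $\mathsf G_\alpha^{m,\mathsf n}(g)$ is independent of $m$ and $\mathsf n$ once they are large. It therefore satisfies this identity for every test family. Uniqueness is Lemma 2.2. ∎

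### 4.3. Proofs of Theorem 1.1 and Corollary 1.2

Part (1) of Theorem 1.1 has just been proved. For part (2), take $B=\mathrm{pt}$ and a parameter $\theta^{(d)}$ with all entries negative. Put $\theta^{(k-1)}=s_{c_k}\theta^{(k)}$.

The recursion of §1.2 applies the reflection $E_c\mapsto W_c-E_cK^{-1}$ and then adds $Q_k$ at the node $c$. Set $K=1$ in Lemma 2.3. It shows that $s_{c_d}\cdots s_{c_{k+1}}$ sends the simple root at $c_k$ to the rank vector of $R_{\square_k}$. Hence $\theta^{(k)}_{c_k}<0$.

In rank zero, $M_v(\theta^{(0)})$ is a point for $v=0$ and is empty otherwise. Lemma 3.1 and Proposition 3.3 now show inductively that all our spaces are proper.

At step $k$, put $c=c_k$. Apply Proposition 4.2 and then Lemma 3.1. Since $E'_c=(W_c-E_c^\circ)K$, we have
$$N=E_c^\circ-E_c'=W_c-(1+K^{-1})E'_c,\qquad E_c=E_c^\circ+Q=E_c'+F,\qquad F=N+Q .$$
This is the recursion of §1.2.

It remains to compute the sign. Passing to standard orientations by (3.1), its exponent is
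$$\chi(E'_c+F,E_{c+1})+\chi(F-N,E_c')+\chi(E_{c-1}+\delta_{c,0}\mathcal O,E'_c).$$
By Serre duality, this is congruent modulo 2 to
$$\chi(F,E_{c+1}-E'_c)+\chi(W_c-N,E'_c).$$
The last term is $2\chi(E_c',E_c')$. So the sign is the $k$-th term of $\varepsilon$, and iterating gives (1.2). ∎

For Corollary 1.2, use Lemma 2.2, the generation theorem [LQW] and Poincaré duality. They show that $\mathsf G_\alpha(g)$ is determined by its integrals against descendents on test families. By (1.1) and [EGL], each such integral is $\mathrm{SW}(\delta)$ times a universal polynomial in intersection numbers on $S$. ∎

### 4.4. Local projective plane

**Example 4.3.** Take $L_1=\mathcal O(-1)$, $L_2=\mathcal O(-2)$, $L=\mathcal O$ and $(d,\beta,n)=(2,2,7)$. Two terms contribute. The partition in the $L_2$-direction gives a point, with sign $-1$. The partition in the $L_1$-direction gives a plane.

Their sum is minus the localization formula for $\chi\big(\mathbb P^3,\mathcal O(-2)\otimes[y]\,[yt\,\mathcal O(-1)]^6\big)$. At $t=1$ it equals
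$$2[y]^4(y^{1/2}+y^{-1/2})(2y+1+2y^{-1}).$$
This agrees with the coefficient of $q^7Q^5$ found by computer in [BKP2], including the relative sign observed there.

**Example 4.4.** Take $\lambda=(2,2)$, with classes $E_{-1}=\mathcal O(4)$, $E_0=\mathcal O+\mathcal O(5)$ and $E_1=\mathcal O(1)$. The virtual dimension is 3. For $f=c_1(E_0|_{\rm pt})^3$, formula (1.2) has three non-zero terms:
$$18+45-27=36.$$
In these terms $c_2(N_4)$ equals $1$, $-3$ and $-5$.

As a check, $M_v$ is the locus $ff'=gg'$ for four linear forms. This is the zero locus of a section of a rank 6 bundle on a $\mathbb P^5$-bundle over $\mathbb P^2\times\mathbb P^2$. The Euler class of that bundle also gives 36.

## 5. Surfaces with a holomorphic 2-form

When $p_g>0$, formula (1.1) simplifies [GT]. The class $[S_\delta]^{\rm vir}$ may be replaced by $\mathrm{SW}(\delta)$ times a point. So on ideal sheaves $\mathsf G_\alpha=\mathrm{SW}(\delta)\,\mathsf C_\alpha$, where
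$$\mathsf C_\alpha(g)=\mathrm{pr}_{1*}\Big(g(\mathcal I'(\delta)-\mathcal I)\ c_{n+n'}\big(-\langle\mathcal I,\mathcal I'(\delta)\rangle\big)\Big)\in H^*(S^{[n]}).$$
This definition makes sense on any surface, including disconnected ones. The operator kills the descendents of $\mathrm{ch}_1(Q)$. So we may assume that all determinants are pulled back from $S$.

### 5.1. Universality

Call a class *universal* if it is a linear combination of push-forwards along copies of $S$ of products of:

- diagonals and Chern classes of $S$;
- first Chern classes of given line bundles;
- Chern characters of given families.

**Lemma 5.1.** *For fixed $n'-n$, the operator $\mathsf C_\alpha$ takes universal classes to universal classes, by a rule independent of $S$, $\delta$ and $n$.*

*Proof.* By Carlsson–Okounkov [CO], the correspondence is a product of two exponentials in Nakajima operators labelled by $\delta$ and $K-\delta$. The annihilation operators act first. They lower degree, so only finitely many terms act on a given class.

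By Lehn [Leh], Nakajima operators are universal iterated commutators of operators defined by the incidence variety $S^{[n+1,n]}$. These operators involve classes from $S$ and powers of the first Chern class of the tautological line bundle $\mathcal L$.

On the incidence variety, $\mathcal I_n-\mathcal I_{n+1}=\mathcal L\otimes\mathcal O_\Delta$. This variety is the projectivization of $\mathcal I_n$ over $S^{[n]}\times S$. It is also the projectivization of the two-term complex $\mathcal I_{n+1}^\vee[1]$ over $S^{[n+1]}\times S$. Both have the expected dimension. The projective bundle formula now shows that these operators preserve universal classes. ∎

By Lemma 2.2, this rule is the polynomial extension of $\mathsf C_\alpha$ to arbitrary $N$.

### 5.2. The integrand

Regard the signed integrand
$$\mathsf I=(-1)^\varepsilon\widehat A(\mathsf H^f)\,\mathrm{ch}[-\mathsf T^m]$$
as a function of the $\widetilde Q_\square$. On $S$, the product of $\mathcal O_p$ with a class of rank zero vanishes. So adding $\mathcal O_p\otimes U$ to $\widetilde Q_\square$ multiplies $\mathsf I$ by a multiplicative class $\mathsf y_\square(U)$, associated with an invertible power series $\mathsf y_\square(z)$.

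Introduce independent variables $q_\square$, and put
$$\mathsf Y_\square(z)=-q_\square\,z\,\mathsf y_\square(z).$$
Let $z_\square=O(q_\square^{-1})$ be the solution of $\mathsf Y_\square(z)=1$. Let $\mathsf I_{\boldsymbol\delta}(z)$ be the value of $\mathsf I$ at $\widetilde Q_\square=e^{z_\square}(\mathcal O(\delta_\square)-\mathcal O)$.

**Proposition 5.2.** *Suppose $\delta_\square^2=\delta_\square K$ for all $\square$. Summing over all $\alpha_k$ with $c_1(\alpha_k)=\delta_{\square_k}$, we have*
$$\sum\prod_\square q_\square^{\chi(\widetilde Q_\square)}\ \mathsf C_{\alpha_1}\cdots\mathsf C_{\alpha_d}(\mathsf I)=\mathsf I_{\boldsymbol\delta}(z)\prod_\square\big(z_\square\mathsf Y'_\square(z_\square)\big)^{\delta_\square^2}\prod_{\square'\prec\square}\frac{(1-\mathsf Y_\square(z_{\square'}))^{\delta_{\square'}^2}}{(z_{\square'}-z_\square)^{\delta_\square\delta_{\square'}}}.$$
*The right side is expanded in the $q_\square^{-1}$ and in the ratios $q_\square/q_{\square'}$ with $\square'\prec\square$.*

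### 5.3. Proof of Proposition 5.2

In Steps 1–4, $S\subset\mathbb P^3$ is a smooth surface of degree 5 or 6, and each $\delta_\square$ is $0$ or $K$. Let $C\subset S$ be a smooth canonical curve. It has genus $K^2+1$, and $\kappa=K|_C$ satisfies $\chi(\kappa)=0$.

**Step 1: restriction to $C$.** The class $c_{n+n'}(-\langle\mathcal I',\mathcal I\rangle)$ is the virtual class of the scheme of length $k=n'-n$ quotients of $\mathcal I$ [GT]. For push-forwards of descendents, this equals $(-1)^k$ times the virtual class of the scheme of quotients of $\mathcal I|_C$.

For a trivial bundle in place of $\mathcal I$, this comparison is proved equivariantly by Oprea–Pandharipande [OP]. To deduce our case, take a locally free resolution
$$0\to A\to H\boxtimes\mathcal O_S(-m)\to\mathcal I\to0 .$$
On both $S$ and $C$, the Quot scheme of $\mathcal I$ is cut out of that of $H\boxtimes\mathcal O_S(-m)$ by a section of the bundle of maps from $A$ to the quotient. Apply the splitting principle to $H$.

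For $\delta=0$ we apply this with $\mathcal I$ and $\mathcal I'$ exchanged. For $\delta=K$ we first use Serre duality, which gives another factor $(-1)^k$. In both cases $Q=F/N$ becomes a subsheaf of $G=N(K)|_C$, and the relative virtual tangent class is $R\mathcal Hom_C(Q,G-Q)$. So by [Sie], $\mathsf C_\alpha$ is the push-forward from the scheme of subsheaves $Q\subset G$, where:

- for $\delta=0$, $Q$ has rank 0 and the sign is $(-1)^{\chi(Q)}$;
- for $\delta=K$, $Q$ has rank 1 and the sign is $+1$.

**Step 2: polynomiality on $C$.** For any flat family $G$ of rank one sheaves on $C$, these push-forwards are given by fixed polynomials in the Künneth components of $\mathrm{ch}(G)$.

Indeed, the scheme parametrizes length $k$ quotients of a two-term complex, either $G$ or $G^\vee[1]$. It is quasi-smooth over the smooth stack of length $k$ sheaves on $C$. The stack of such sheaves with a full flag is proper and generically finite of degree $k!$ over that stack. Its pullback is a tower of virtual projective bundles over $C^k$. The projective bundle formula gives the claim.

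By Lemma 2.2, these polynomials compute $\mathsf C_\alpha$ for every $N$.

**Step 3: evaluation.** For a class $Q$ on $C$, put $\mathsf X=Q|_{\rm pt}$ and $U=R\Gamma(Q)$. Since $b_1(S)=0$, its push-forward to $S$ has the same Chern character as
$$(K-\mathcal O)\,\mathsf X+\mathcal O_pU .$$
By Lemma 2.3, the class $G=\widetilde N_\square(K)|_C$ therefore has the Chern character of
$$\kappa+\mathcal O_p\otimes\mathsf R,\qquad \mathsf R=(K^2)\sum_{\square'\prec\square}\mathsf X_{\square'} .$$
As a function of $\widetilde Q_\square$, the integrand has the form $\Phi(\mathsf X)\,q^{\operatorname{rk}U}\mathsf y(U)$. We drop the index $\square$.

By Step 2, it suffices to compute with the sheaf $G=\kappa\oplus\bigoplus_i\mathcal O_pe^{\rho_i}$. We localize with respect to the torus with weights $\rho_i$. A fixed subsheaf has the form $Q_0\oplus\bigoplus_{i\in\mathcal J}\mathcal O_pe^{\rho_i}$, with $Q_0\subset\kappa$.

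In rank 0, each $i\in\mathcal J$ contributes $-e^{-\rho_i}$ to the normal bundle. Including the sign and the integrand, its factor is $-\mathsf Y(\rho_i)$. Summing over $\mathcal J$ gives
$$\Phi(0)\prod_i(1-\mathsf Y(\rho_i)).\tag{5.1}$$

In rank 1, $Q_0=\kappa(-D)$ with $D\in C^{(k)}$. Let $\eta$ and $\vartheta$ be the point class and the theta class on $C^{(k)}$, and put $z=-\eta$. Then
$$\mathrm{ch}\,\mathsf X=e^z,\qquad\mathrm{ch}\,R\Gamma(Q_0)=-(k+\vartheta)e^z$$
by [ACGH, Ch. VIII]. An index $i\notin\mathcal J$ contributes $1/(\rho_i-z)$, and an index $i\in\mathcal J$ contributes $-\mathsf Y(\rho_i)/(\rho_i-z)$.

Macdonald's formula states that
$$\int_{C^{(k)}}a(\eta)\,e^{\vartheta b(\eta)}=\mathrm{Coeff}_{\eta^k}\ a(\eta)\,(1+\eta b(\eta))^{K^2+1}.$$
Combined with Lagrange inversion, it gives for any power series $\varphi$
$$\sum_k\int_{C^{(k)}}\varphi(z)\,(q\mathsf y(z))^{-k}e^{-\vartheta\mathsf y'/\mathsf y}=\varphi(z_*)\big(z_*\mathsf Y'(z_*)\big)^{K^2},\qquad\mathsf Y(z_*)=1 .$$
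The rank 1 contribution is therefore
$$\Phi(e^{z_*})\,\big(z_*\mathsf Y'(z_*)\big)^{K^2}\prod_i\frac{1-\mathsf Y(\rho_i)}{\rho_i-z_*}.\tag{5.2}$$

The factors in (5.1) and (5.2) are invertible power series in $\rho_i$. So both formulas extend to virtual classes $\mathsf R$.

**Step 4: iteration.** The class $\mathsf R$ involves only the $\mathsf X_{\square'}$ of earlier boxes. After applying (5.1) or (5.2) to the last box, the integrand therefore has the same form as before. Repeating for all boxes proves the proposition for our special surfaces.

**Step 5: arbitrary surfaces.** Divide both sides by the term with $F_k=N_k(\delta_{\square_k})$ for all $k$. Since $-1/z_\square=q_\square\mathsf y_\square(z_\square)$, this is also the leading term of the right side.

Every coefficient on either side is now a universal polynomial in $\chi(\mathcal O_S)$ and the intersection numbers of $K,L_1,L$ and the $\delta_\square$. On the left this follows from Lemma 5.1.

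Both sides are multiplicative under disjoint unions. On the left, this holds for ideal sheaves because the Hilbert schemes and the kernel of $\mathsf C$ factor. It then holds for all $N$ by Lemma 2.2. So the identity holds on the semigroup generated by the numerical data of Steps 1–4.

This semigroup spans the linear space defined by the equations $\delta_\square^2=\delta_\square K$. To see this, let $L_1$ and $L$ run over multiples of $K$.

- The case $\boldsymbol\delta=0$, for quintics and sextics, spans the coordinates not involving $\boldsymbol\delta$.
- One non-zero $\delta_\square$ then gives the coordinates $\delta_\square^2$, $\delta_\square L_1$ and $\delta_\square L$.
- Two non-zero entries give the coordinates $\delta_\square\delta_{\square'}$.

A spanning semigroup is Zariski dense, and the proposition follows. ∎

### 5.4. Proof of Theorem 1.3

Put
$$\mathsf H'=\sum_k\langle N_k-F_k,F_k\rangle,\qquad\mathsf D=\sum_k\big\langle F_k,\ E^{(k-1)}_{c_k+1}-E^{(k-1)}_{c_k}\big\rangle .$$
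Adding one box at a time and using Serre duality gives $\mathsf H^f=\mathsf H'+\mathsf D-\mathsf D^\vee$. Also $\varepsilon=\operatorname{rk}\mathsf D$.

Substitute $\widetilde Q_\square=x_\square(\mathcal O(\delta_\square)-\mathcal O)+\mathcal O_pU_\square$, where $x_\square=e^{z_\square}$ and the roots of the $U_\square$ are independent characters. Lemma 2.3 and Riemann–Roch give
$$\mathsf H'=\sum_\square\Big(\delta_\square^2-\delta_\square^2x_\square^{-1}-U_\square^\vee+\sum_{\square'\prec\square}\delta_\square\delta_{\square'}\,\frac{x_{\square'}}{x_\square}\Big).\tag{5.3}$$

The coefficient of the trivial character in $\mathsf D$ has two sources.

- The constant parts $K^{-j}$ of the $F_k$. For the box $(i,j)$, the second slot is zero if $i\ge j$ and is $K^{i+1-j}$ if $i<j$. These terms give $\sigma_\lambda$.
- The pairing of $x_\square(\mathcal O(\delta_\square)-\mathcal O)$ with itself. Modulo point classes, this class occurs in the $F_k$ exactly along the hook of $\square$. Each of the $\ell(\square)$ boxes of the leg pairs with its predecessor, giving $-\ell(\square)\delta_\square^2$.

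On non-trivial characters, $\widehat A=e/[\ \cdot\ ]$, and dualizing changes $e$ by $(-1)^{\rm rank}$. Hence
$$\mathsf I=(-1)^{\sigma_\lambda+\sum\ell(\square)\delta_\square^2}\ e\Big(\mathsf H'-\sum\delta_\square^2\Big)\ \Big[\sum\delta_\square^2-\mathsf T\Big].\tag{5.4}$$

We read off $\mathsf Y_\square$ from the dependence on $U_\square$. The Euler class contributes $(-z)^{-1}$, which cancels the factor $-z$ in the definition of $\mathsf Y_\square$. Adding $u\,\mathcal O_p$ to $E$ multiplies the bracket by
$$\frac{[y/u]}{[u]}\prod_{\square\in\lambda}\frac{[ut^{c(\square)}]^2}{[ut^{c(\square)+1}][ut^{c(\square)-1}]}=q^{-1}\mathcal Y_\lambda(u).$$
The hook and the rim hook of $\square$ have the same contents. So for $q_\square=q^{h(\square)}$ we obtain $\mathsf Y_\square(z)=Y_\square(e^z)$.

This specialization is allowed, because $h(\square')>h(\square)$ whenever $\square'\prec\square$. It gives the correct power of $q$, because
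$$\chi(E)=\chi(E_{\boldsymbol\delta})+\sum_\square h(\square)\,\chi(\widetilde Q_\square).$$

Finally, insert (5.4) with $U=0$ into Proposition 5.2. By (5.3), the Euler class is
$$\prod_\square(-z_\square)^{-\delta_\square^2}\prod_{\square'\prec\square}(z_{\square'}-z_\square)^{\delta_\square\delta_{\square'}}.$$
It cancels the denominators of Proposition 5.2 and turns $z_\square\mathsf Y'_\square(z_\square)$ into $-x_\square Y'_\square(x_\square)$. Multiply by $\prod_\square\mathrm{SW}(\delta_\square)$ and sum over $\lambda$ and $\boldsymbol\delta$. By (2.1) and Theorem 1.1, the result is $Z_d$. ∎

## References

- [ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of algebraic curves I*, Springer (1985).
- [AHH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. (2023).
- [AKL] N. Arbesfeld, M. Kool, T. Laarakker, *Vafa–Witten invariants from wall-crossing for framed sheaves*, arXiv:2602.07898.
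- [BKLT] A. Bojko, N. Kuhn, H. Liu, F. Thimm, *Wall-crossing for equivariant DT4 invariants*, arXiv:2608.23515.
- [BKP1] Y. Bae, M. Kool, H. Park, *Counting surfaces on Calabi–Yau 4-folds I: Foundations*, arXiv:2208.09474.
- [BKP2] Y. Bae, M. Kool, H. Park, *Counting surfaces on Calabi–Yau 4-folds II: DT–PT₀ correspondence*, arXiv:2402.06526.
- [Boj] A. Bojko, *Wall-crossing for Calabi–Yau fourfolds: framework, tools, and applications*, arXiv:2507.05922.
- [Cal] D. Calaque, *Shifted cotangent stacks are shifted symplectic*, Ann. Fac. Sci. Toulouse (2019).
- [CK] H.-L. Chang, Y.-H. Kiem, *Poincaré invariants are Seiberg–Witten invariants*, Geom. Topol. (2013).
- [CO] E. Carlsson, A. Okounkov, *Exts and vertex operators*, Duke Math. J. (2012).
- [DKO] M. Dürr, A. Kabanov, C. Okonek, *Poincaré invariants*, Topology (2007).
- [DW] A. Doan, T. Walpuski, *On counting associative submanifolds and Seiberg–Witten monopoles*, arXiv:1712.08383.
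- [EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. (2001).
- [GSY] A. Gholampour, A. Sheshmani, S.-T. Yau, *Nested Hilbert schemes on surfaces: virtual fundamental class*, Adv. Math. (2020).
- [GT] A. Gholampour, R. P. Thomas, *Degeneracy loci, virtual cycles and nested Hilbert schemes II*, arXiv:1902.04128.
- [HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, Cambridge (2010).
- [Joy] D. Joyce, *Enumerative invariants and wall-crossing formulae in abelian categories*, arXiv:2111.04694.
- [Leh] M. Lehn, *Chern classes of tautological sheaves on Hilbert schemes of points on surfaces*, Invent. Math. (1999).
- [LQW] W.-P. Li, Z. Qin, W. Wang, *Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces*, Math. Ann. (2002).
- [Maf] A. Maffei, *A remark on quiver varieties and Weyl groups*, Ann. Sc. Norm. Super. Pisa (2002).
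- [Moc] T. Mochizuki, *Donaldson type invariants for algebraic surfaces*, Lecture Notes in Math. 1972 (2009).
- [Nak1] H. Nakajima, *Lectures on Hilbert schemes of points on surfaces*, AMS (1999).
- [Nak2] H. Nakajima, *Reflection functors for quiver varieties and Weyl group actions*, Math. Ann. (2003).
- [NN] K. Nagao, H. Nakajima, *Counting invariant of perverse coherent sheaves and its wall-crossing*, IMRN (2011).
- [NY] H. Nakajima, K. Yoshioka, *Perverse coherent sheaves on blowup III*, Kyoto J. Math. (2011).
- [OkP] A. Okounkov, R. Pandharipande, *The local Donaldson–Thomas theory of curves*, Geom. Topol. (2010).
- [OP] D. Oprea, R. Pandharipande, *Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics*, Geom. Topol. (2021).
- [OT] J. Oh, R. P. Thomas, *Counting sheaves on Calabi–Yau 4-folds, I*, Duke Math. J. (2023).
- [Par1] H. Park, *Virtual pullbacks in Donaldson–Thomas theory of Calabi–Yau 4-folds*, arXiv:2110.03631.
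- [Par2] H. Park, *Shifted symplectic pushforwards*, arXiv:2406.19192.
- [Sch] M. Schimpf, *Stable pairs on local curves and Bethe roots*, arXiv:2409.09508.
- [Sie] B. Siebert, *Virtual fundamental classes, global normal cones and Fulton's canonical classes*, in *Frobenius manifolds*, Vieweg (2004).
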